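\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diag}{diag}
\newcommand{\lv}{\lvert}
\newcommand{\rv}{\rvert}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\oCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\og}{\overline{g}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Four-manifolds with positive total $\sigma_2$-curvature]{The topology of four-manifolds with positive total $\sigma_2$-curvature}
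\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chang, Gursky and Yang showed that a closed four-manifold with positive Yamabe constant and positive total $\sigma_2$-curvature carries a metric of positive Ricci curvature. We address the question of which simply connected four-manifolds satisfy these hypotheses. The known obstructions are those to positive scalar curvature and the strict Hitchin--Thorpe inequality $2\chi>3\lv\tau\rv$. First, we show that all connected sums of copies of $S^2\times S^2$, and $k\CP\#l\oCP$ for $k\leq4l+3$ and $l\leq4k+3$, satisfy the hypotheses. Second, we show that the known obstructions are the only ones, up to homeomorphism, for spin manifolds and for manifolds with $b_2\leq44$. Third, we show that the same is true whenever $2\chi-3\lv\tau\rv\geq\chi/59+11$. This settles asymptotically more than $99$ percent of the homeomorphism types. The metrics collapse to quotients of $S^3$, and their total $\sigma_2$-curvature comes from poles of the limiting density.
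\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The $\sigma_k$-curvatures of Viaclovsky~\cite{Viaclovsky} are the elementary symmetric functions of the eigenvalues of the Schouten tensor. Their link with topology is strongest for $k=2$ in dimension four. There
\begin{equation}
\label{eqn:sigma2}
\sigma_2=\frac18\left(\frac13R^2-\lv\Ric\rv^2\right),
\end{equation}
and the Euler characteristic $\chi$ and signature $\tau$ of a closed oriented manifold satisfy
\begin{equation}
\label{eqn:cgb}
4\pi^2(2\chi\pm3\tau)=\int_M\left(2\lv W^\pm\rv^2+4\sigma_2\right)\dvol .
\end{equation}
In particular, the total $\sigma_2$-curvature is conformally invariant. We call a closed four-manifold \emph{$\sigma_2$-positive} if it admits a metric with positive Yamabe constant and $\int\sigma_2>0$. Chang, Gursky and Yang~\cite{CGY1,CGY2} proved that every such metric is conformal to one for which $\sigma_2$ is a positive constant and $0<\Ric<\frac{R}{2}g$.

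This theorem is one of the main reasons for studying the $\sigma_k$-curvatures and their generalizations. Among the latter are Case's weighted $\sigma_k$-curvatures~\cite{Case1,Case2}, which are meant to do for Ricci solitons and quasi-Einstein metrics what the $\sigma_k$-curvatures do for Einstein metrics. For any such program one wants to know how much topological information the positivity of $\sigma_2$ carries. This has remained unclear in the original setting.

There are two known restrictions on a simply connected $\sigma_2$-positive manifold. First, it has a metric of positive scalar curvature. By the theorems of Lichnerowicz, Donaldson and Freedman~\cite{Lichnerowicz,Donaldson,Freedman}, it is therefore homeomorphic to a connected sum $m(S^2\times S^2)$ or $k\CP\#l\oCP$. Second, \eqref{eqn:cgb} gives the strict Hitchin--Thorpe inequality $2\chi>3\lv\tau\rv$. For $k\CP\#l\oCP$ this reads
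\[ k\leq5l+3\quad\text{and}\quad l\leq5k+3 . \]
Sha and Yang~\cite{ShaYang} constructed metrics of positive Ricci curvature on all of these connected sums, with no restriction on $k$ and $l$. The problem of deciding which of them are $\sigma_2$-positive goes back to~\cite{CGY1}; see also Chang's survey~\cite{Chang}. The examples given there are $S^4$, the del Pezzo surfaces, and a few connected sums with small Betti numbers. Connected sums cannot go much further, since each neck costs the total $\sigma_2$-curvature of the round sphere, which is the largest possible value. To our knowledge, only finitely many simply connected examples have been known.

Our first result gives infinitely many examples, with their standard smooth structures.

\begin{thm}
\label{thm:smooth}
The following manifolds are $\sigma_2$-positive:
\begin{enumerate}
\item $m(S^2\times S^2)$ for every $m\geq0$;
\item $k\CP\#l\oCP$ for all $k,l\geq0$ with $k\leq4l+3$ and $l\leq4k+3$.
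\end{enumerate}
\end{thm}

Our second result shows that the two restrictions above come very close to classifying the homeomorphism types.

\begin{thm}
\label{thm:homeo}
Let $N$ be a closed, simply connected, smooth four-manifold which admits a metric of positive scalar curvature and satisfies $2\chi>3\lv\tau\rv$. Suppose that at least one of the following holds:
\begin{enumerate}
\item $N$ is spin;
\item $b_2\leq44$ or $\min\{b^+,b^-\}\leq6$;
\item $2\chi-3\lv\tau\rv\geq\frac{\chi}{59}+11$.
\end{enumerate}
Then $N$ is homeomorphic to a $\sigma_2$-positive manifold.
\end{thm}

In cases (1) and (2) this is a complete classification up to homeomorphism. Condition (3) says that $\lv\tau\rv\leq\frac{39}{59}\chi-\frac{11}{3}$, while the Hitchin--Thorpe inequality says that $\lv\tau\rv<\frac23\chi$. Thus, ordered by Euler characteristic, the types covered by (3) make up an asymptotic fraction $\frac{117}{118}$ of all candidates. We do not decide the whole remaining wedge; the smallest case left open is $7\CP\#38\oCP$. We also do not identify the smooth structures of the examples which lie outside Theorem~\ref{thm:smooth}.

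Combining these results with~\cite{CGY1,CGY2} gives the following.

\begin{cor}
There are simply connected closed four-manifolds, of arbitrarily large Euler characteristic and with $\lv\tau\rv/\chi$ arbitrarily close to $\frac{39}{59}$, which carry metrics of constant positive $\sigma_2$-curvature with $0<\Ric<\frac{R}{2}g$.
\end{cor}

Einstein metrics of positive scalar curvature have positive Yamabe constant and positive total $\sigma_2$-curvature. Our results show that these two properties alone cannot bound the topology of an Einstein four-manifold.

The starting point of the proof is that $S^3\times S^1$ has $R>0$ and $\sigma_2=0$. We regard it as $S^3$ with a constant density, given by the length of the circle. The linearization of $\sigma_2$ there is a divergence, so a smooth change of the density has no first-order effect on the total $\sigma_2$-curvature. A change with poles contributes the sum of its fluxes. We realize the poles as fixed points of a circle action on an orbifold. Each fixed point has an integer charge, and the charges must sum to zero. However, the flux at a pole is proportional to the \emph{absolute value} of the charge. Hence every pole increases the total $\sigma_2$-curvature; see Theorem~\ref{thm:orbifold}. We then take finite quotients and resolve the singular points by Ricci-flat spaces, which costs arbitrarily little. Approaching the Hitchin--Thorpe line becomes an arithmetic problem, and the number $59$ comes from a solution modulo $25$.

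Several ingredients are borrowed. Gaining Ricci curvature by inserting bubbles along short circles is an idea of Sha and Yang~\cite{ShaYang} and Anderson~\cite{Anderson}. Near the poles our metrics are given by the Jones--Tod generalization~\cite{JonesTod} of the Gibbons--Hawking ansatz~\cite{GibbonsHawking}, whose hyperbolic case was used by LeBrun~\cite{LeBrun}. The way they collapse resembles Foscolo's construction on the $K3$ surface~\cite{Foscolo}. The singularities we resolve are the $T$-singularities of Koll\'ar and Shepherd-Barron~\cite{KSB}, and our use of involutions follows the Kummer-type construction of LeBrun and Singer~\cite{LeBrunSinger}.

Section~\ref{sec:algebra} contains the arithmetic. Section~\ref{sec:orbifold} shows that $\sigma_2$-positivity survives resolution by Ricci-flat spaces. Section~\ref{sec:bundle} constructs the orbifolds and computes their curvature. Section~\ref{sec:quotient} determines the topology of their resolved quotients. Section~\ref{sec:geography} proves Theorems~\ref{thm:smooth} and~\ref{thm:homeo}.

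\section{Algebraic Preliminaries}
\label{sec:algebra}

In this section we describe the groups which occur at the singular points of our orbifolds, and then the finite data from which the orbifolds are built.

\begin{lem}
\label{lem:group}
Let $p,e$ be positive integers, and let $a$ be an integer such that $a$ and $a-e$ are prime to $p$. Let $\Gamma(p,e,a)\subset U(2)$ be generated by
\[ \exp\left(\frac{2\pi i}{e}\right)I\quad\text{and}\quad\diag\left(\exp\frac{2\pi ia}{pe},\ \exp\frac{2\pi i(a-e)}{pe}\right). \]
Then $\Gamma(p,e,a)$ is cyclic of order $pe$ and acts freely on $S^3$. Its intersection with $SU(2)$ has order $\gcd(2p,2a-e)$.
\end{lem}

\begin{proof}
The second generator has order $p$ modulo scalars, and its $p$-th power is a power of the first generator. Hence the group has order $pe$. Since $a$ and $a-e$ are prime to $p$, each diagonal entry maps the group onto the $pe$-th roots of unity. Both maps are therefore injective, so the group is cyclic and acts freely.

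The determinants of the generators are $\exp(2\pi i\cdot2p/pe)$ and $\exp(2\pi i(2a-e)/pe)$. Thus the kernel of the determinant has order $\gcd(pe,2p,2a-e)$. If $e$ is even, then $2p$ divides $pe$. If $e$ is odd, then $\gcd(2p,2a-e)$ is odd and so divides $p$. In both cases $pe$ can be omitted.
\end{proof}

Our building blocks are of two kinds. Each is assigned a pair $(\chi,\kappa)$, which will turn out to be its contribution to the Euler characteristic and to $2\chi+3\tau$.

\begin{defn}
\label{defn:chain}
Let $p\geq2$. A \emph{$p$-chain} consists of positive integers $e_1,\dotsc,e_s$ whose sum is divisible by $p$, together with residues $a_1,\dotsc,a_s$ prime to $p$ such that $a_{j+1}\equiv a_j-e_j\pmod p$. We require that each of the numbers
\[ d_j:=\frac{\ell_j^2}{pe_j},\qquad\ell_j:=\gcd(2p,2a_j-e_j), \]
is an integer, and that $\ell_j=pe_j$ for at least one $j$. We set
\[ \chi:=\sum_jd_j+\frac1p\sum_je_j,\qquad\kappa:=\sum_j\frac{4}{pe_j} . \]
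\end{defn}

Substituting into the definition verifies that the following are chains. In $L_9$ and $L_{25}$, the pair in the column $(e_j)$ is repeated three and five times, respectively.
\[
\begin{array}{c|c|c|c|c}
 & p & (e_j) & (a_j) & (d_j)\\ \hline
L_5 & 5 & 1,4 & 3,2 & 5,5\\
L_8 & 8 & 2,2,2,2 & 1,7,5,3 & 16,1,4,1\\
L_9 & 9 & (2,4)^3 & 1,8,4,2,7,5 & 18,1,2,9,2,1\\
L_{25} & 25 & (1,4)^5 & 3,2,23,22,18,17,13,12,8,7 & 1,25,1,1,1,1,25,1,1,1
\end{array}
\]
The condition $\ell_j=pe_j$ holds for $j=1$ in the first three rows and for $j=7$ in the last.

\begin{defn}
A \emph{cluster} is one of the following lists of integers, each of which has sum zero:
\begin{gather*}
K_1=(4,-1,-1,-1,-1),\qquad K_2=(2,-1,-1),\qquad K_3=(1,-1),\\
K_4=(4,-2,-1,-1),\qquad K_5=(4,-4,1,-1).
\end{gather*}
Its pair $(\chi,\kappa)$ is the sum over its entries $e$ of the values
\begin{equation}
\label{eqn:points}
\begin{array}{c|cccccc}
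e & 1 & -1 & 2 & -2 & 4 & -4\\ \hline
(\chi,\kappa) & (1,4) & (1,0) & (2,2) & (2,6) & (1,1) & (1,3)
\end{array}
\end{equation}
\end{defn}

It is convenient to replace $\chi$ by $H:=(\chi+\kappa)/6$. For a simply connected closed four-manifold with $\kappa=2\chi+3\tau$, we have
\begin{equation}
\label{eqn:Hkappa}
H=1+b^+,\qquad\kappa=4+5b^+-b^- .
\end{equation}
The values for our blocks are
\begin{equation}
\label{eqn:blocks}
\begin{array}{c|ccccc|cccc}
 & K_1 & K_2 & K_3 & K_4 & K_5 & L_5 & L_8 & L_9 & L_{25}\\ \hline
\chi & 5 & 4 & 2 & 5 & 4 & 11 & 23 & 35 & 59\\
\kappa & 1 & 2 & 4 & 7 & 8 & 1 & 1 & 1 & 1\\
H & 1 & 1 & 1 & 2 & 2 & 2 & 4 & 6 & 10
\end{array}
\end{equation}

\begin{lem}
\label{lem:sums}
Let $n\geq1$ and $0\leq m\leq3n-2$. There is a collection of $n$ clusters of types $K_1,K_2,K_3$ with total $(H,\kappa)=(n,n+m)$.
\end{lem}

\begin{proof}
Write $m=3q+r$ with $r\in\{0,1,2\}$. Then $q+r\leq n$. Take $q$ copies of $K_3$, $r$ copies of $K_2$, and $n-q-r$ copies of $K_1$.
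\end{proof}

\section{Orbifolds and their resolutions}
\label{sec:orbifold}

In this section we reduce the construction of $\sigma_2$-positive manifolds to a problem about orbifolds. All of our orbifolds are four-dimensional and oriented, and they have isolated singular points. For a Riemannian manifold or orbifold $X$, set
\[ \kappa(X):=\frac{1}{4\pi^2}\int_X\left(2\lv W^+\rv^2+4\sigma_2\right)\dvol . \]
The integrand is the Chern--Weil form of $2\mathrm{e}+p_1$, where $\mathrm{e}$ is the Euler class. Hence $\kappa(X)$ is independent of the metric when $X$ is closed, and it equals $2\chi+3\tau$ when $X$ is a closed manifold.

Let $\Gamma\subset SO(4)$ be a finite group acting freely on $S^3$. A complete four-manifold is \emph{ALE with group $\Gamma$} if the complement of a compact set is identified with the complement of a ball in $\bR^4/\Gamma$, in such a way that the metric is $dy^2+O(\lv y\rv^{-4})$, with the corresponding decay of derivatives. We use the following free quotients of the Gibbons--Hawking spaces; see~\cite{Suvaina,Wright}.

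\begin{prop}
\label{prop:ale}
Let $\Gamma\subset U(2)$ be a cyclic group which acts freely on $S^3$, and set $\ell=\lv\Gamma\cap SU(2)\rv$. Suppose that $\lv\Gamma\rv$ divides $\ell^2$. Then there is a Ricci-flat K\"ahler ALE space $Z_\Gamma$ with group $\Gamma$ such that
\[ \chi(Z_\Gamma)=\frac{\ell^2}{\lv\Gamma\rv},\qquad\pi_1(Z_\Gamma)=\Gamma/(\Gamma\cap SU(2)) . \]
The inclusion of the end induces the quotient map on fundamental groups.
\end{prop}

In the usual notation these are the groups $\frac{1}{dh^2}(1,dhm-1)$ with $\gcd(m,h)=1$. Here $\ell=dh$, and $Z_\Gamma$ is the quotient of an $A_{\ell-1}$ space by a free action of $\bZ_h$. For the scalar groups of orders $1$, $2$ and $4$ one obtains $\bC^2$, the Eguchi--Hanson space $T^\ast S^2$, and its quotient $T^\ast\mathbb{RP}^2$. Their Euler characteristics are $1$, $2$ and $1$.

A Ricci-flat K\"ahler surface has $W^+=0$. The Gauss--Bonnet formula for ALE spaces gives $\int\lv W\rv^2=8\pi^2(\chi(Z_\Gamma)-\lv\Gamma\rv^{-1})$. Therefore, with a bar denoting the reversed orientation,
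\begin{equation}
\label{eqn:kappa_ale}
\kappa(Z_\Gamma)=0,\qquad\kappa(\overline{Z}_\Gamma)=4\left(\chi(Z_\Gamma)-\lv\Gamma\rv^{-1}\right).
\end{equation}

\begin{prop}
\label{prop:gluing}
Let $(X,g)$ be a closed connected orbifold with $R\geq0$ and $R\not\equiv0$, and suppose that $\int_X\sigma_2>0$. Let $M$ be obtained by replacing a neighborhood of each singular point by a Ricci-flat ALE space $Z_i$ with the same group. Then $M$ is $\sigma_2$-positive, and
\[ \kappa(M)=\kappa(X)+\sum_i\kappa(Z_i) . \]
\end{prop}

\begin{proof}
The conformal Laplacian of $g$ is positive. Changing $g$ conformally by its first eigenfunction, we may assume that $R\geq c>0$. This does not change $\int\sigma_2$.

In normal coordinates at a singular point, $g=dx^2+O(\lv x\rv^2)$. Putting $x=ty$ on the end of $Z_i$ gives $t^2g_{Z_i}=dx^2+O(t^4\lv x\rv^{-4})$. Set $\rho=t^{2/3}$. On the annulus $\rho\leq\lv x\rv\leq2\rho$, the $j$-th derivatives of both error terms are $O(\rho^{2-j})$. Interpolating between the two metrics there with a cutoff function gives metrics $g_t$ on $M$ whose curvature is uniformly bounded on the annuli. The annuli have volume $O(\rho^4)$, and $g_t$ is Ricci-flat inside them. Letting $t\to0$ yields the formula for $\kappa(M)$, as well as
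\[ \int_M\sigma_2(g_t)\dvol_{g_t}\longrightarrow\int_X\sigma_2(g)\dvol_g>0 . \]

It remains to check that the Yamabe constant is positive. Let $\Omega_t$ be the union of the annuli and the regions they enclose. It has volume $O(\rho^4)$. We have $R\geq c$ off $\Omega_t$ and $R\geq-C$ on $\Omega_t$. Each $Z_i$ satisfies the scale-invariant Sobolev inequality $\lVert u\rVert_4\leq C\lVert\nabla u\rVert_2$ for compactly supported $u$. Moreover, $g_t$ is uniformly equivalent to $t^2g_{Z_i}$ up to a fixed radius $\lv x\rv=r_0$. Using a fixed cutoff function and H\"older's inequality, we obtain
\[ \int_{\Omega_t}u^2\leq C\rho^2\int_M\left(\lv\nabla u\rv^2+u^2\right) \]
for all $u\in C^\infty(M)$. Consequently
\[ \int_M\left(6\lv\nabla u\rv^2+Ru^2\right)\geq\int_M\left(6\lv\nabla u\rv^2+cu^2\right)-C\rho^2\int_M\left(\lv\nabla u\rv^2+u^2\right), \]
and the conformal Laplacian of $g_t$ is positive for small $t$.
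\end{proof}

\section{The total $\sigma_2$-curvature of a collapsing circle bundle}
\label{sec:bundle}

We now construct orbifolds to which Proposition~\ref{prop:gluing} applies. Let $\og$ be the unit round metric on $S^3$. In this section $\Delta$, $\ast$ and the norms of one-forms on $S^3$ refer to $\og$.

\subsection{The metrics}

Fix a nonempty finite set of points $q_i\in S^3$, called \emph{poles}. Fix also nonzero integers $e_i$, called \emph{charges}, such that $\sum e_i=0$. Let $w$ be the solution with mean zero of
\[ \Delta w=-2\pi\sum_ie_i\delta_{q_i} . \]
If $r$ is the distance to $q_i$, then $w-\frac{e_i}{2}\cot r$ is smooth and harmonic near $q_i$. The two-form $\ast dw$ is closed on $S^3\setminus\{q_i\}$, and its periods lie in $2\pi\bZ$. Hence there is a principal circle bundle $X^\circ\to S^3\setminus\{q_i\}$ with a connection form $\theta$, of period $2\pi$ on the fibers, such that $d\theta=\ast dw$.

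Choose a smooth function $U\geq0$ on $S^3\setminus\{q_i\}$ which equals $\lv w\rv$ near each pole. For $\eps>0$, define
\begin{equation}
\label{eqn:metric}
g_\eps:=V\og+\eps^2V^{-1}\theta^2,\qquad V:=1+\eps U .
\end{equation}
Let $X$ be obtained from $X^\circ$ by adding one point over each pole. We call these points poles as well.

\begin{lem}
\label{lem:smooth}
The metric $g_\eps$ extends to a smooth orbifold metric on $X$. Near $q_i$ the orbifold is $\bC^2/\bZ_{\lv e_i\rv}$, where both $\bZ_{\lv e_i\rv}$ and the circle act by scalars. We can orient $X$ so that these coordinates are positively oriented exactly when $e_i>0$.
\end{lem}

\begin{proof}
Set $e=\lv e_i\rv$, and let $x\in\bR\times\bC$ be normal coordinates at $q_i$. Consider the Hopf map
\begin{equation}
\label{eqn:hopf}
x=\left(\lv z_1\rv^2-\lv z_2\rv^2,\ 2z_1\overline{z}_2\right).
\end{equation}
Then $r=\lv z\rv^2$. If $\alpha$ is the standard connection form of this map, then $r\alpha$ is smooth on $\bC^2$ and
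\[ \lv dz\rv^2=\frac{\lv dx\rv^2}{4r}+r\alpha^2 . \]
Choose the orientation of the coordinates $x$, according to the sign of $e_i$, so that $e\,d\alpha=\ast d(\frac{e_i}{2}\cot r)$. A bundle with connection over a simply connected base is determined by its curvature. We may therefore identify $X^\circ$ near $q_i$ with a punctured neighborhood of the origin in $\bC^2/\bZ_e$, in such a way that $\theta=e(\alpha+\beta)$ for a smooth one-form $\beta$ defined near $q_i\in S^3$. Changing the sign of $e_i$ reverses the orientation of $x$, which gives the claim about orientations.

We can write $V=\frac{\eps e}{2r}(1+rf)$ and $\og=\lv dx\rv^2+r^2k$, where the function $f$ and the tensor $k$ are smooth in $z$. Then
\[ \frac{g_\eps}{2\eps e}-\lv dz\rv^2=\frac{f}{4}\lv dx\rv^2+\frac{r(1+rf)}{4}k+\frac{2(r\alpha)\beta+r\beta^2-f(r\alpha)^2}{1+rf} . \]
The right-hand side is smooth and vanishes at $z=0$.
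\end{proof}

\subsection{Their curvature}

The next result is the analytic heart of the paper.

\begin{thm}
\label{thm:orbifold}
For all sufficiently small $\eps>0$, the scalar curvature of $g_\eps$ is positive away from the poles. Moreover,
\begin{equation}
\label{eqn:total}
\int_X\sigma_2(g_\eps)\dvol_{g_\eps}=\pi^2\eps^2\sum_i\lv e_i\rv+O(\eps^3) .
\end{equation}
\end{thm}

\begin{proof}
Let $h+u^2\vartheta^2$ be a circle-invariant metric over a three-manifold $(B,h)$, and set $F=d\vartheta$. In an orthonormal frame whose vertical vector has index $0$, the Kaluza--Klein formulae read
\begin{gather*}
\Ric_{00}=-\frac{\Delta_hu}{u}+\frac{u^2}{4}F_{jk}F_{jk},\qquad\Ric_{0j}=\frac{1}{2u^2}\nabla_k\left(u^3F_{jk}\right),\\
\Ric_{jk}=\Ric^h_{jk}-\frac{\nabla_j\nabla_ku}{u}-\frac{u^2}{2}F_{jl}F_{kl} .
\end{gather*}
We take $h=V\og$, $u=V^{-1/2}$ and $F=\eps\ast dw$. With $f=\frac12\log V$, the conformal transformation laws give
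\[ -\frac{\Delta_hu}{u}=\frac{\Delta f}{V},\qquad\Ric^h-\frac{\nabla_h^2u}{u}=2\og-2\,df\otimes df-(\Delta f)\og . \]
Also $d(u^3\ast_hF)=\eps\,d(V^{-2}dw)$. It follows that
\[ V\Ric=\diag(0,2,2,2)+\Pi , \]
where
\begin{align*}
\Pi_{00}&=\frac{\eps\Delta U}{2V}+\frac{\eps^2\left(\lv dw\rv^2-\lv dU\rv^2\right)}{2V^2},\\
\Pi_{0j}&=\pm\frac{\eps^2}{V^2}\bigl(\ast(dU\wedge dw)\bigr)_j,\\
\Pi_{jk}&=-\Pi_{00}\delta_{jk}+\frac{\eps^2(w_jw_k-U_jU_k)}{2V^2} .
\end{align*}
The components on the right refer to the corresponding $\og$-orthonormal frame.

Near each pole, $U=\pm w$ is harmonic. Hence $\Pi$ vanishes identically in a neighborhood of the poles which is independent of $\eps$. On the complement of this neighborhood,
\[ V=1+O(\eps),\qquad\Pi=O(\eps),\qquad\Pi_{00}=\frac{\eps}{2}\Delta U+O(\eps^2) . \]
Thus $R=V^{-1}(6+\tr\Pi)>0$ for small $\eps$. By~\eqref{eqn:sigma2},
\[ 8V^2\sigma_2=4\Pi_{00}+\frac13(\tr\Pi)^2-\lv\Pi\rv^2 . \]
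The volume form is $\eps V\theta\wedge\dvol_{\og}$. Therefore
\[ \int_X\sigma_2\dvol_{g_\eps}=\frac{\pi\eps^2}{2}\int_{S^3\setminus\{q_i\}}\Delta U\dvol_{\og}+O(\eps^3) . \]
Finally, $U-\frac{\lv e_i\rv}{2}\cot r$ is smooth near $q_i$. The divergence theorem shows that the last integral equals $2\pi\sum\lv e_i\rv$.
\end{proof}

\begin{remark}
For a warped product $h+v^2dt^2$, the $\sigma_2$-curvature is, up to normalization, the weighted $\sigma_2$-curvature of $(B,h,v\dvol_h)$ with dimensional parameter one, in the sense of~\cite{Case2}. The computation above uses that this invariant vanishes on the round $S^3$ with constant density, and that its linearization there is $-\frac12\Delta\dot v$.
\end{remark}

\begin{lem}
\label{lem:bott}
It holds that $\kappa(X)=\sum_{e_i>0}4/e_i$.
\end{lem}

\begin{proof}
The Killing field which generates the circle action vanishes exactly at the poles. We apply Bott's residue formula~\cite{Bott,BaumCheeger}. Its proof applies Stokes' theorem to the complement of small balls around the zeros, so on an orbifold each residue is divided by the order of the local group. A zero with rotation weights $(\lambda_1,\lambda_2)$ has residue $1$ for the Euler class and residue $(\lambda_1^2+\lambda_2^2)/(\lambda_1\lambda_2)$ for $p_1$. By Lemma~\ref{lem:smooth}, $\lambda_1=\lambda_2$ if $e_i>0$, and $\lambda_1=-\lambda_2$ if $e_i<0$. The residue of $2\mathrm{e}+p_1$ is therefore $4/e_i$ in the first case and zero in the second.
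\end{proof}

\section{Quotients and their topology}
\label{sec:quotient}

By Lemma~\ref{lem:bott}, the number $\kappa$ is small when the positive poles have large local groups. Proposition~\ref{prop:ale} applies to the scalar group of order $e$ only for $e\in\{1,2,4\}$. To obtain larger groups, we place the positive poles on the axis of a rotation and pass to the quotient.

\begin{defn}
A \emph{configuration} is a nonempty finite collection of clusters, together with any number of copies of a single chain. A configuration may in addition be declared \emph{dihedral}. Its pair $(H,\kappa)$ is the sum of the pairs of its blocks, plus $(1,0)$ if it is dihedral. We allow the collection of clusters to be empty if there is at least one chain.
\end{defn}

\begin{prop}
\label{prop:configuration}
For every configuration there is a closed, oriented, simply connected, $\sigma_2$-positive four-manifold $M$ whose invariants~\eqref{eqn:Hkappa} are those of the configuration.
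\end{prop}

\begin{proof}
Let $p$ be the modulus of the chain, or $p=1$ if there is no chain. Set $\zeta=\exp(2\pi i/p)$, and consider the isometries
\[ \gamma(y_1,y_2)=(\zeta y_1,y_2),\qquad\iota(y_1,y_2)=(\overline{y}_1,-y_2) \]
of $S^3\subset\bC^2$. Let $G$ be generated by $\gamma$ and $\iota$ if the configuration is dihedral, and by $\gamma$ otherwise. Call the circle $\{y_1=0\}$ the \emph{axis}. The group $G$ acts freely on $\{y_1y_2\neq0\}$, and $\iota$ acts on the axis by a half turn.

\emph{Step 1: The poles.} Along the axis, place the charges $e_1,\dotsc,e_s$ of each copy of the chain, one after another. In the dihedral case, do this on half of the axis and repeat it on the other half using $\iota$. In $\{y_1y_2\neq0\}$, place $\frac1p\sum e_j$ orbits of charge $-1$ for each copy of the chain. Place there also one orbit of charge $e$ for each entry $e$ of each cluster. The charges are $G$-invariant and sum to zero. Form $(X,g_\eps)$ as in Section~\ref{sec:bundle}, with $U$ chosen to be $G$-invariant.

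\emph{Step 2: Lifting the group.} The base $S^3\setminus\{q_i\}$ is simply connected and $\gamma$ preserves $d\theta$. Hence $\gamma$ lifts to an automorphism of $(X^\circ,\theta)$, which is unique up to the circle action. Its $p$-th power is a rotation of the fibers, so we may choose a lift of order $p$. We again call it $\gamma$. Over each arc of the axis between consecutive poles, $\gamma$ rotates the fibers by a constant $\zeta^a$. Changing the lift adds an arbitrary constant to all of these exponents.

Consider a pole of charge $e>0$ on the axis. Choose the coordinates in~\eqref{eqn:hopf} so that $\gamma$ multiplies the second component of $x$ by $\zeta$. The differential of $\gamma$ at the pole is then represented by $\diag(\lambda,\mu)$ with $\lambda\overline{\mu}=\zeta$. The rotations over the two adjacent arcs are
\[ \lambda^e=\zeta^a\quad\text{and}\quad\mu^e=\zeta^{a-e} . \]
Thus the exponent drops by $e$ across the pole. The direction in which it drops is the same at every positive pole, because it is determined by $\gamma$ and the orientation of $S^3$. We list the charges in this direction and choose the lift so that the exponents are the residues $a_j$ of the chain. These are prime to $p$, so $\langle\gamma\rangle$ acts freely on $X^\circ$. The local group of the quotient at the $j$-th pole is $\Gamma(p,e_j,a_j)$.

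In the dihedral case, $\iota$ preserves $w$ and reverses the orientation of $S^3$. It therefore lifts to a map with $\iota^\ast\theta=-\theta$, which preserves the metric and orientation of $X$. Each map $\iota\gamma^j$ fixes exactly two points of $S^3$, and it acts on the fibers over them as a reflection. Its square is a constant rotation of the fibers, and hence is the identity. So the lifts generate a copy of $G$. Each of the $p$ involutions $\iota\gamma^j$ has four fixed points in $X^\circ$, at which its differential is $-I$. These $4p$ points give four singular points of $X/G$ with group $\{\pm I\}$.

\emph{Step 3: The resolution.} At each pole of $X/G$, use the complex coordinates of Lemma~\ref{lem:smooth}. If the pole is off the axis, its local group is scalar of order $1$, $2$ or $4$. If it is on the axis, Lemma~\ref{lem:group} and Definition~\ref{defn:chain} show that its local group satisfies the hypothesis of Proposition~\ref{prop:ale}. In either case we insert the space $Z_\Gamma$. It has its complex orientation if the charge is positive, and the reversed orientation otherwise. At the four additional points of the dihedral case we insert Eguchi--Hanson spaces with their complex orientation. Call the result $M$. By Theorem~\ref{thm:orbifold} and Proposition~\ref{prop:gluing}, $M$ is $\sigma_2$-positive.

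\emph{Step 4: The characteristic numbers.} We have $\chi(X^\circ)=0$ and $\kappa(X/G)=\kappa(X)/\lv G\rv$. Hence Lemma~\ref{lem:bott}, Proposition~\ref{prop:gluing} and~\eqref{eqn:kappa_ale} express $(\chi(M),\kappa(M))$ as a sum of local contributions:
\begin{itemize}
\item The $j$-th pole of a chain contributes $(d_j,4/pe_j)$.
\item A pole off the axis with group $\Gamma$ contributes $(\chi(Z_\Gamma),4/e)$ if $e>0$, and $(\chi(Z_\Gamma),4\chi(Z_\Gamma)-4/\lv e\rv)$ if $e<0$. These are the values~\eqref{eqn:points}.
\item In the dihedral case, removing the $4p$ fixed points leaves a quotient of Euler characteristic $-2$. Adding the four Eguchi--Hanson spaces gives a total contribution $(6,0)$, that is, $(H,\kappa)=(1,0)$.
\end{itemize}
These add up to the invariants of the configuration.

\emph{Step 5: The fundamental group.} The group $\pi_1(X^\circ)$ is generated by a fiber. Every block has a pole of charge $-1$, near which the fiber is contractible in $X^\circ$. So $X^\circ$ is simply connected, and it remains so when finitely many points are removed. The complement of the poles and singular points in $X/G$ therefore has fundamental group $G$.

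By Proposition~\ref{prop:ale} and van Kampen's theorem, $\pi_1(M)$ is a quotient of $G$. In this quotient, the stabilizer of any point resolved by a simply connected space becomes trivial. If $p>1$, then some pole on the axis has $\ell_j=pe_j$. Its resolution is simply connected and its stabilizer is $\langle\gamma\rangle$. In the dihedral case the Eguchi--Hanson spaces kill $\iota$ as well. Hence $\pi_1(M)=1$.
\end{proof}

\section{The geography of $\sigma_2$-positive manifolds}
\label{sec:geography}

It remains to choose the configurations. Since $\sigma_2$-positivity does not depend on the orientation, we may assume that $b^+\leq b^-$. By~\eqref{eqn:Hkappa}, this and the strict Hitchin--Thorpe inequality together say that
\[ 1\leq\kappa\leq4H . \]
The inequality $b^-\leq4b^++3$ is equivalent to $\kappa\geq H$.

\subsection{The standard smooth structures}

We first identify the manifolds which come from a single cluster. We use the following fact about rational blow-downs~\cite[Lemma~5.1]{Gompf}. Suppose that an embedded sphere of self-intersection $-4$ meets a sphere of self-intersection $-1$ transversely in one point. Then replacing a neighborhood of the first sphere by the disc bundle of $T^\ast\mathbb{RP}^2$ gives the same smooth manifold as blowing down the second.

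\begin{lem}
\label{lem:clusters}
The manifolds which Proposition~\ref{prop:configuration} associates to the single clusters $K_1,\dotsc,K_5$ are diffeomorphic to
\[ 3\oCP,\qquad2\oCP,\qquad S^4,\qquad\CP\#2\oCP,\qquad\CP\#\oCP , \]
respectively.
\end{lem}

\begin{proof}
Let $M'$ be obtained from $X$ by replacing each singular point $\bC^2/\bZ_{\lv e\rv}$ by its minimal resolution, which is a disc bundle over $S^2$. The circle action extends to $M'$ and fixes the zero section, which has self-intersection $-e$. A circle bundle over a punctured three-sphere is determined by its Euler numbers. Hence $M'$ is determined by the self-intersections of its fixed spheres and the charges of its isolated fixed points.

Blowing up a point of a fixed sphere lowers its self-intersection by one and creates a pole of charge $-1$. The exceptional sphere meets the fixed sphere transversely in one point. The same operation with the opposite orientation creates a pole of charge $1$.

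Now $S^4$ has a circle action which fixes a two-sphere, and the Hirzebruch surface $F_n$ has one which fixes two sections of self-intersection $\pm n$. Comparing fixed point data identifies $M'$ as follows:
\begin{itemize}
\item for $K_1$ and $K_2$, it is $S^4$ blown up four times and twice, respectively;
\item for $K_3$, it is the suspension $S^4$ of the Hopf action;
\item for $K_4$, it is $F_2$ blown up twice on the negative section;
\item for $K_5$, it is $F_3$ blown up once on the negative section and once, with the opposite orientation, on the positive section.
\end{itemize}
When $\lv e\rv=2$, the disc bundle is the Eguchi--Hanson space. When $\lv e\rv=4$, passing from $M'$ to $M$ is a rational blow-down, and so undoes one of the blow-ups. The result follows, since $F_2\#\oCP\cong\CP\#2\oCP$ and $F_3\cong\CP\#\oCP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Consider a configuration which consists only of clusters and is not dihedral. Place the clusters in disjoint balls in $S^3$. Each cluster has total charge zero, so $X^\circ$ is trivial over the complement of the balls. Thus $M$ is obtained from the manifolds of Lemma~\ref{lem:clusters} by repeatedly removing neighborhoods of circles and gluing the boundaries by bundle maps of $S^1\times S^2$.

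In a simply connected four-manifold $M_1$ every circle is unknotted, and the complement of its neighborhood is $M_1\#(S^2\times D^2)$. Gluing this to the corresponding complement in a simply connected $M_2$ gives the connected sum of $M_1$, $M_2$ and an $S^2$-bundle over $S^2$. Hence $M$ is a connected sum of copies of $\CP$, $\oCP$ and $S^2\times S^2$. Recall that $(S^2\times S^2)\#\CP\cong2\CP\#\oCP$, and similarly with the orientation reversed. So if $M$ is not spin, then it is diffeomorphic to $b^+\CP\#b^-\oCP$.

Take $m+1$ copies of $K_3$. Then $M$ is obtained from the parallelizable manifold $X^\circ$ by adding points, so it is spin. It has $b^+=b^-=m$, and hence is $m(S^2\times S^2)$. This proves (1).

For (2), we must realize each pair with $H\leq\kappa\leq4H$, other than the pair $(1,4)$ of $S^4$, by a manifold which is not spin.
\begin{itemize}
\item If $\kappa\leq4H-2$, use Lemma~\ref{lem:sums} with $n=H$. At least one cluster is $K_1$ or $K_2$.
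\item If $\kappa=4H-1$ and $H\geq2$, use $K_4$ and $H-2$ copies of $K_3$.
\item If $\kappa=4H$ and $H\geq2$, use $K_5$ and $H-2$ copies of $K_3$.
\end{itemize}
In each case Lemma~\ref{lem:clusters} shows that $M$ has a summand $\oCP$, so it is not spin. The only remaining pair is $(H,\kappa)=(1,3)$. This is $\oCP$, which carries the Fubini--Study metric.
\end{proof}

\subsection{Approaching the Hitchin--Thorpe line}

For $\kappa<H$ we use the chains.

\begin{proof}[Proof of Theorem~\ref{thm:homeo}]
As recalled in the introduction, $N$ is homeomorphic to $m(S^2\times S^2)$ or to $b^+\CP\#b^-\oCP$. If $N$ is spin or $\kappa\geq H$, then Theorem~\ref{thm:smooth} applies. So suppose that $1\leq\kappa<H$.

It suffices to find a configuration with invariants $(H,\kappa)$. Indeed, Proposition~\ref{prop:configuration} then gives a simply connected manifold $M$ with positive scalar curvature and the same $b^\pm$ as $N$. Its signature is nonzero, so $M$ is not spin. Hence it is homeomorphic to $b^+\CP\#b^-\oCP$. All the sums below are read off from~\eqref{eqn:blocks}.

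Suppose that (2) holds. If $\kappa\geq H/2$, take $H-\kappa$ copies of $L_5$ and $2\kappa-H$ copies of $K_1$. Assume therefore that $\kappa<H/2$. If $b^+\leq6$, then $H\leq7$. If $b_2\leq44$, then the identity $b_2=6H-\kappa-2$ gives $H\leq8$, and also $\kappa\geq2$ when $H=8$. This leaves eleven pairs. They are realized as follows, where $D$ indicates that the configuration is dihedral:
\[
\begin{array}{c|l@{\qquad}c|l@{\qquad}c|l}
(3,1) & D+L_5 & (6,1) & L_9 & (7,3) & D+L_8+2K_1\\
(4,1) & L_8 & (6,2) & D+L_8+K_1 & (8,2) & 2L_8\\
(5,1) & D+L_8 & (7,1) & D+L_9 & (8,3) & L_9+2K_1\\
(5,2) & L_8+K_1 & (7,2) & L_9+K_1 & &
\end{array}
\]

Suppose that (3) holds. Since $\chi=6H-\kappa$, the hypothesis $59\kappa\geq\chi+649$ implies that $10\kappa-H\geq109$. Set
\[ j=\left\lceil\frac{H-\kappa}{9}\right\rceil,\qquad m=\kappa-H+9j,\qquad n=H-10j . \]
Then $j\geq1$ and $0\leq m\leq8$. Moreover,
\[ 9n=10\kappa-H-10m\geq29 , \]
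so $n\geq4$ and $m\leq3n-2$. Take $j$ copies of $L_{25}$, together with the $n$ clusters given by Lemma~\ref{lem:sums}. The invariants of this configuration are
\[ (10j+n,\ j+n+m)=(H,\kappa) . \qedhere \]
\end{proof}

\begin{remark}
The configuration consisting of $j$ copies of $L_{25}$ has $\chi=59j$ and $\tau=-39j$. For $j=1$ it gives a $\sigma_2$-positive manifold homeomorphic to $9\CP\#48\oCP$, for which $2\chi+3\tau=1$. We do not know whether $2\chi-3\lv\tau\rv=1$ can hold on $\sigma_2$-positive manifolds of arbitrarily large Euler characteristic.
\end{remark}

\end{document}
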